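\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title[Nonlinear random Schr\"odinger equation]{Scattering and Gaussian fluctuations for the nonlinear random Schr\"odinger equation}
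\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation in dimension $d\le3$ with a random potential that is white in time and stationary in space. For every power $1+\frac4{3d}<p<1+\frac4d$, focusing or defocusing, and for every nonzero strength of the noise, each solution of finite mass almost surely scatters to a solution of the linear It\^o-Schr\"odinger equation. The same holds for $p=1+\frac4d$, with mass below that of the ground state in the focusing case. As a result, no soliton survives and the far field becomes complex Gaussian. The exponent $1+\frac4{3d}$ is sharp for $d=2,3$.
\end{abstract}
\maketitle

\section{Introduction}

A wave beam that crosses a long stretch of a random medium loses its coherence and breaks up into speckle. In the paraxial and white noise approximations the beam solves the It\^o-Schr\"odinger equation \cite{DP}, with the propagation distance in the role of time, and the speckle is expected to be a complex Gaussian field. For a weak medium, a Gaussian limit for the Fourier transform of the wave was proved by Gu and Komorowski \cite{GK}, following \cite{BKR}. In the physical variables, Garnier and S{\o}lna \cite{GS} treated the fourth moment, and Bal and Nair \cite{BN,BN2} treated all moments.

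These works concern a linear medium. An intense beam changes the refractive index, which adds a term $\kappa|\phi|^{p-1}\phi$ to the equation; the Kerr effect corresponds to $p=3$. Without noise, this term may govern the long time behavior. In the focusing case there are solitons, which never disperse, and for $p<1+\frac4d$ their mass can be arbitrarily small. For $p\le1+\frac2d$ the nonlinearity is long range, and even small smooth solutions are not asymptotically linear \cite{Barab}. The basic question is whether the nonlinearity or the randomness prevails at large distances.

The stochastic nonlinear equation is known to be globally well posed in $L^2$ for various classes of noise, see \cite{dBD,Hornung} for subcritical powers and \cite{FX,Zhang} for the critical one. Much less is known at large times. Herr, R\"ockner and Zhang \cite{HRZ} proved scattering when the noise has finite total quadratic variation, and with high probability when it is strong and does not conserve mass. Fan, Xu and Zhao \cite{FXZ} treated the defocusing mass-critical equation in $d=3$ with a noise that is small and localized in space. None of these noises models a statistically homogeneous lossless medium, which acts on the wave at all times and pumps energy into it at a constant rate. The erosion of solitons by randomness has been studied numerically \cite{DDM} and in weak noise limits \cite{Garnier}. To our knowledge, the long time behavior in a fixed homogeneous medium has not been determined before, even for small data.

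We show that the randomness prevails. If $1+\frac4{3d}<p\le1+\frac4d$, then every $L^2$ solution is almost surely asymptotic to a solution of the linear It\^o-Schr\"odinger equation, see Theorem \ref{t.main}. The noise may be arbitrarily weak. The only restriction on the data is the usual one that excludes collapse in the focusing critical case. The result covers the Kerr nonlinearity in $d=1$ and $d=2$. It implies that the nonlinear far field converges to a complex Ornstein-Uhlenbeck process, see Theorem \ref{t.gauss}. The scaling there, with a noise of fixed strength and diffusively large frequencies, was posed as a problem in \cite[Section 3]{GK}.

The proof has two parts. The first is a decay estimate for the linear equation that is uniform over the unit ball of $L^2$, see Theorem \ref{t.lin}. The free equation has no such estimate. We write the local mass as the terminal value of a positive martingale, and show that the quadratic variation of its logarithm stays bounded. This controls all moments, although only the fourth moment equation is used, and it gives scattering for data that are already dispersed. The second part deals with general data. Since $\kappa|\phi|^{p-1}$ is a real potential, the noise can nearly cancel it, at a cost in probability that depends only on the mass. Every solution therefore has a fixed positive chance to disperse, and a zero-one law finishes the argument.

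Section \ref{s.main} contains the statements and Section \ref{s.disc} comments on them. Section \ref{s.wp} covers well-posedness. The three theorems are proved in Sections \ref{s.lin}, \ref{s.nl} and \ref{s.gauss}, and the complementary results in Section \ref{s.comp}.

\section{Main result}\label{s.main}

Let $d\in\{1,2,3\}$ and $\kappa\in\R$. We consider
\begin{equation}\label{e.main}
i\partial_t\phi+\frac12\Delta\phi-V(t,x)\circ\phi=\kappa|\phi|^{p-1}\phi,\qquad \phi(0)=\phi_0\in L^2(\R^d).
\end{equation}
Here $V=\partial_tB$, where $B$ is a real centered Gaussian field with
\[
\E[B(t,x)B(s,y)]=(t\wedge s)R(x-y).
\]
Throughout the paper, $R$ is a Schwartz function whose Fourier transform $\hat R(k)=\int R(x)e^{-ik\cdot x}dx$ is strictly positive. The product is in the Stratonovich sense. With $N(\phi):=\kappa|\phi|^{p-1}$, the It\^o form of \eqref{e.main} is
\[
d\phi=\Big(\frac i2\Delta\phi-\frac12R(0)\phi-iN(\phi)\phi\Big)dt-i\phi\,dB.
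\]
We write $\|\cdot\|_b$ for the norm of $L^b(\R^d)$, and assume that
\begin{equation}\label{e.range}
1<p\le1+\tfrac4d,\qquad\text{and}\qquad\|\phi_0\|_2<\|Q\|_2\ \text{ if }p=1+\tfrac4d\text{ and }\kappa<0,
\end{equation}
where $Q$ is the ground state of $\frac12\Delta Q+|\kappa|Q^p=Q$. A pair $(a,b)\in(2,\infty)^2$ is \emph{admissible} if $\frac2a=d(\frac12-\frac1b)$.

\begin{proposition}\label{p.wp}
Under \eqref{e.range}, equation \eqref{e.main} has a unique global adapted mild solution whose paths are continuous in $L^2$ and belong to $L^a_{\rm loc}([0,\infty);L^b)$ for all admissible pairs. It is a Markov process and $\|\phi(t)\|_2=\|\phi_0\|_2$.
\end{proposition}

Let $S(t)=e^{it\Delta/2}$, and let $U(t,s)$ be the random propagator of \eqref{e.main} with $\kappa=0$. Our main result is the following.

\begin{theorem}\label{t.main}
Assume \eqref{e.range} and $p>1+\frac4{3d}$. There is a random $\phi_+\in L^2(\R^d)$ such that, almost surely,
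\begin{equation}\label{e.scat}
\lim_{t\to\infty}\|\phi(t)-U(t,0)\phi_+\|_2=0.
\end{equation}
More precisely, let $1<\alpha<\alpha_*:=\frac{3d}4(p-1)$. Then, almost surely as $t\to\infty$,
\begin{equation}\label{e.rates}
\int_t^{t+1}\|\phi(s)\|_{2p}^p\,ds=O(t^{-\alpha}),\qquad\|\phi(t)-U(t,0)\phi_+\|_2=O(t^{1-\alpha}).
\end{equation}
\end{theorem}

To describe the statistics of the wave, define the compensated field
\[
X^\eps_\xi(s):=\eps^{-d/2}\,\hat\phi\Big(\frac1{\eps^2}+s,\frac\xi\eps\Big)\exp\Big\{\frac{is|\xi|^2}{2\eps^2}\Big\}.
\]
The parameter $\eps$ only sets the scale of observation; it does not appear in the equation. Let $\mathsf g$ be the centered Gaussian density on $\R^d$ with covariance matrix $-\nabla^2R(0)$. Let $X_\xi$ be the stationary centered complex Gaussian process with
\[
\E[X_\xi(s)\overline{X_\xi(s')}]=\|\hat\phi_0\|_2^2\,\mathsf g(\xi)\,e^{-\frac12R(0)|s-s'|},\qquad\E[X_\xi(s)X_\xi(s')]=0.
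\]

\begin{theorem}\label{t.gauss}
Under the assumptions of Theorem \ref{t.main}, for any $s_1,\ldots,s_n\in\R$, any bounded Lipschitz $\Phi:\mathbb C^n\to\R$ and any compact $\mathcal K\subset\R^d$,
\[
\lim_{\eps\to0}\int_{\mathcal K}\Big|\E\,\Phi\big(X^\eps_\xi(s_1),\ldots,X^\eps_\xi(s_n)\big)-\E\,\Phi\big(X_\xi(s_1),\ldots,X_\xi(s_n)\big)\Big|\,d\xi=0.
\]
\end{theorem}

In particular, the far field intensity is asymptotically exponentially distributed. The integration in $\xi$ appears because $\hat\phi(t)$ is only an $L^2$ function. Both theorems rest on the next estimate.

\begin{theorem}\label{t.lin}
For $2\le b\le m<\infty$ there is $C$ such that, for all $f\in L^2$ and $t\ge0$,
\begin{equation}\label{e.lin}
\big(\E\|U(t,0)f\|_b^m\big)^{1/m}\le C(1+t)^{-\frac{3d}2(\frac12-\frac1b)}\|f\|_2+Ce^{-\frac12R(0)t}\|S(t)f\|_b.
\end{equation}
\end{theorem}

\section{Discussion}\label{s.disc}

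\subsection{On the exponent $1+\frac4{3d}$}
Under the noise, the momentum of the wave diffuses, so its width grows like $t^{3/2}$. For the mean intensity this is classical \cite{JK}. Theorem \ref{t.lin} says that the individual realizations fill this region. The nonlinear potential then has size $t^{-\alpha_*}$, which is integrable precisely when $p>1+\frac4{3d}$. Below this value scattering fails.

\begin{proposition}\label{p.sharp}
Let $\kappa\ne0$, $\phi_0\neq0$, $1<p\le1+\frac4{3d}$ and $p<2$. Then, almost surely, no $\phi_+\in L^2$ satisfies \eqref{e.scat}.
\end{proposition}

The condition $p<2$ is automatic for $d=2,3$, so in these dimensions the scattering problem is settled for all mass-subcritical powers. The case $d=1$, $2\le p\le\frac73$ remains open.

\subsection{Beams above the critical power}
If the mass condition in \eqref{e.range} fails, the solution may blow up. The noise still has a chance to disperse it, whatever the initial data.

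\begin{proposition}\label{p.large}
Let $p=1+\frac4d$ and $\kappa<0$. For every $\phi_0\in L^2$ and $\alpha\in(1,\alpha_*)$, with positive probability the maximal solution is global and satisfies \eqref{e.rates} for some $\phi_+\in L^2$.
\end{proposition}

\subsection{Some additional remarks}

\begin{remark}
Take the focusing cubic equation in $d=1$. Without noise, a generic localized solution resolves into solitons and radiation with a logarithmic phase correction. By Theorem \ref{t.main}, both features disappear under an arbitrarily weak noise. The limit in Theorem \ref{t.gauss} remembers only the mass of $\phi_0$, and does not depend on $\kappa$ or $p$. Our proof gives no useful bound on the lifetime of a soliton.
\end{remark}

\begin{remark}
The strict positivity of $\hat R$ is needed only for the change of measure in Section \ref{s.girs}. The restriction $d\le3$ ensures that $2p$ is the spatial exponent of an admissible pair.
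\end{remark}

\section{Proof of Proposition \ref{p.wp}}\label{s.wp}

\subsection{Preliminaries}
We write $A\les A'$ if $A\le CA'$ with a constant that does not depend on the data or on the running variables. Also, $\la y\ra=(1+|y|^2)^{1/2}$, $L^m_\omega=L^m(\Omega)$, and $(\cF_t)$ is the filtration of $B$. Inner products are linear in the second argument.

Let $\nu=(2\pi)^{-d}\hat R$, so that $\int\nu=R(0)$, and let $\nu_\tau=\tau^{-d}\nu(\cdot/\tau)$. Put $\Gamma(z)=R(0)-R(z)$, which is comparable to $1\wedge|z|^2$. Choose an orthonormal basis $(\epsilon_j)$ of $L^2(\nu\,dk)$ with $\epsilon_j(-k)=\overline{\epsilon_j(k)}$. Then $B=\sum_je_j\beta_j$, where the $\beta_j$ are independent Brownian motions and $e_j(x)=\int e^{ik\cdot x}\epsilon_j(k)\nu(k)dk$. For the Hilbert space valued linear expressions $F$ that occur below, Parseval's identity gives
\begin{equation}\label{e.pars}
\sum_j\|F(e_j)\|^2=\int\|F(e^{ik\cdot})\|^2\nu(k)dk.
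\end{equation}
We also have the Galilean identity
\begin{equation}\label{e.gal}
S(\tau)e^{ik\cdot}S(-\tau)=W_{k,\tau},\qquad W_{k,\tau}w(y):=e^{ik\cdot y-i\tau|k|^2/2}w(y-\tau k).
\end{equation}
Together they yield
\begin{equation}\label{e.sq}
\sum_j|S(\tau)(e_ju)|^2=\nu_\tau*|S(\tau)u|^2,\qquad\sum_j\|e_ju\|_2^2=R(0)\|u\|_2^2.
\end{equation}

Let $(a,b)$ be admissible and $m\ge2$. For adapted $u$ we have the stochastic Strichartz estimate \cite{BM,Hornung}
\begin{equation}\label{e.ss}
\Big\|\int_0^tS(t-s)\big(u(s)\,dB(s)\big)\Big\|_{L^m_\omega L^a_tL^b_x}\les\|u\|_{L^m_\omega L^2_tL^2_x}.
\end{equation}
It follows from the Burkholder-Davis-Gundy (BDG) inequality in $L^a_tL^b_x$, the usual Strichartz estimate and \eqref{e.sq}.

We will often use the forced linear equation
\begin{equation}\label{e.forced}
dv=\Big(\frac i2\Delta v-\frac12R(0)v-iG\Big)dt-iv\,dB
\end{equation}
with adapted $G$. By It\^o's formula, $d\|v\|_2^2=2\,{\rm Im}\la v,G\ra dt$. Thus $U(t,s)$ is an isometry. For fixed $s,t$ it is almost surely unitary, since its adjoint has the chaos expansion of the time-reversed equation and is an isometry as well. If $I=[s,s+1]$ and $\|v(s)\|_2+\|G\|_{L^1(I;L^2)}\le A$ with $A$ deterministic, then, by \eqref{e.ss},
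\begin{equation}\label{e.unit}
\sup_I\|v\|_2\le A,\qquad\|v\|_{L^m_\omega L^a(I;L^b)}\les A.
\end{equation}

\begin{lemma}\label{l.gron}
Let $b,m\in[2,\infty)$, $s_0\le s\le t\le s_0+T$, and let $v$ solve \eqref{e.forced}. Then
\[
\|S(t-s)v(s)\|_{L^m_\omega L^b_x}\le C_T\Big\|\,\|S(t-s_0)v(s_0)\|_b+\int_{s_0}^s\|S(t-s')G(s')\|_b\,ds'\Big\|_{L^m_\omega}.
\]
\end{lemma}

\begin{proof}
The process $w_s=S(t-s)v(s)$ solves
\begin{equation}\label{e.w}
dw=-\Big(\frac12R(0)w+iS(t-s)G\Big)ds-i\sum_jE_jw\,d\beta_j,\qquad E_j:=S(t-s)e_jS(s-t).
\end{equation}
By \eqref{e.sq} and Young's inequality, $\|(\sum_j|E_jw|^2)^{1/2}\|_b^2\le R(0)\|w\|_b^2$. By the BDG inequality in $L^b$, the squared $L^m_\omega L^b_x$ norm of the stochastic integral is thus at most $C\int_{s_0}^s\|w_{s'}\|_{L^m_\omega L^b_x}^2ds'$. Summing the Picard series of \eqref{e.w} gives the claim.
\end{proof}

\subsection{A priori bounds}
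For the rest of the paper, set
\[
r=p+1,\qquad\gamma=d\Big(\frac12-\frac1r\Big)\in(0,1),\qquad q=\frac2\gamma\ge r,
\]
\[
\cX(I)=L^q(I;L^r),\qquad\cW(I)=L^{\frac1{1-\gamma}}(I;L^{\frac r{p-1}}).
\]
The pair $(q,r)$ is admissible. H\"older's inequality gives
\begin{equation}\label{e.hold}
\|hu\|_{L^{q'}(I;L^{r'})}\le\|h\|_{\cW(I)}\|u\|_{\cX(I)},\qquad\|N(u)\|_{\cW(I)}\les|I|^{1-\frac d4(p-1)}\|u\|_{\cX(I)}^{p-1}.
\end{equation}
The local theory is as in \cite{dBD,Hornung}, since the noise enters only through \eqref{e.ss}. One cuts off the nonlinearity when the $\cX$ norm exceeds a small constant, solves by contraction in $L^q_\omega\cX$ on a short interval using \eqref{e.ss} and \eqref{e.hold}, and restarts. This gives a unique maximal solution, which continues as long as its $\cX$ norm is finite. It conserves the mass, by It\^o's formula after a spatial regularization. Uniqueness gives the Markov property. Proposition \ref{p.wp} is therefore a consequence of the next lemma with $h=0$.

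\begin{lemma}\label{l.apriori}
Fix $T,K,M$, with $M<\|Q\|_2$ in the focusing critical case. Let $\phi$ solve \eqref{e.main} on $[0,T^*)$ with $N(\phi)$ replaced by $N(\phi)-h$, where $h$ is real and adapted. Then, uniformly in $h$ and $\|\phi_0\|_2\le M$,
\[
\lim_{A\to\infty}\bbP\big[\|\phi\|_{\cX([0,T\wedge T^*))}>A,\ \|h\|_{\cW([0,T])}\le K\big]=0.
\]
\end{lemma}

\begin{proof}
We argue as in \cite{FX}. Suppose that, on $J=[t_0,t_1]$,
\[
u(t)=S(t-t_0)u_0-i\int_{t_0}^tS(t-s)(N(u)-h)u\,ds+z(t),\qquad\|u_0\|_2\le M.
\]
There are $\epsilon,A_1>0$, depending on $M$, such that $\|u\|_{\cX(J)}\le A_1$ whenever $|J|$, $\|h\|_{\cW(J)}$ and $\|z\|_{\cX(J)}$ are at most $\epsilon$. For $p<1+\frac4d$, this follows from \eqref{e.hold} by a continuity argument. For $p=1+\frac4d$, Dodson's theorems \cite{Dodson} state that the solution $u^0$ with $h=z=0$ is global and that $\|u^0\|_{\cX(\R)}\le C(M)$. We cut $J$ into boundedly many pieces on which $u^0$ is small in $\cX$. Applying \eqref{e.hold} and a continuity argument on each piece in turn gives $\|u-u^0\|_{\cX(J)}\le C'(M)\epsilon$.

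Now partition $[0,T]$ by stopping times, ending an interval when its length reaches $\delta\le\epsilon$ or the $\cW$ norm of $h$ on it reaches $\epsilon$. If $\|h\|_{\cW}\le K$, there are at most $T/\delta+C(K,\epsilon)$ intervals. On each of them, let $z$ be the sum of the stochastic convolution and the It\^o correction. By \eqref{e.ss} and the conservation of mass, $\E\|z\|_{\cX}^4\les M^4\delta^2$. Hence $\|z\|_\cX\le\epsilon$ on all intervals, outside an event of probability $O(\delta)$.
\end{proof}

\section{Proof of Theorem \ref{t.lin}}\label{s.lin}

In this section $\psi(t)=U(t,0)f$. We measure concentration by
\[
\sI(u):=\sum_{n\in\mathbb Z^d}\|u\|_{L^2(n+[0,1]^d)}^4\le\|u\|_2^4.
\]
For any nonnegative Schwartz function $\tilde\nu$,
\begin{equation}\label{e.bil}
\int\Big|\int\bar u\,v\,e^{ik\cdot y}dy\Big|^2\tilde\nu(k)dk\les\sum_n\|uv\|_{L^1(n+[0,1]^d)}^2\le\sI(u)^{1/2}\,\sI(v)^{1/2},
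\end{equation}
as one sees by expanding the square and using the decay of the Fourier transform of $\tilde\nu$.

\subsection{A weak form of spreading}

\begin{lemma}\label{l.spread}
There is $c_0>0$ such that $\frac1L\int_0^L\E\,\sI(\psi(s))ds\les L^{-c_0}\|f\|_2^4$ for all $L\ge1$ and $f\in L^2$.
\end{lemma}

\begin{proof}
Let $\|f\|_2=1$, $\lambda=1/L$ and $\Psi_s(y,z)=\psi(s,y+\frac z2)\psi(s,y-\frac z2)$. For a bounded operator $K$ acting in the variable $z$, put
\[
\Xi(K)=\lambda\int_0^\infty e^{-\lambda s}\,\E\la\Psi_s,K\Psi_s\ra\,ds,\qquad\text{so that}\quad|\Xi(K)|\le\|K\|.
\]
It suffices to bound $\Xi(K_0)$, where $K_0$ is the multiplication by $e^{-|z|^2}$.

If $[\Delta,K]$ is bounded, It\^o's formula gives $\frac d{ds}\E\la\Psi_s,K\Psi_s\ra=\E\la\Psi_s,(\cL K)\Psi_s\ra$, with
\[
\cL K=-i[\Delta,K]-\mathcal DK,\qquad\mathcal DK=2\int\big[\cos\tfrac{k\cdot z}2,[\cos\tfrac{k\cdot z}2,K]\big]\nu(k)dk.
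\]
This is the classical fourth moment equation in operator form. It implies
\begin{equation}\label{e.res}
|\Xi((\lambda-\cL)K)|=\lambda|\la\Psi_0,K\Psi_0\ra|\le\lambda\|K\|.
\end{equation}
The map $\mathcal D$ is bounded in the operator norm. It multiplies the kernel of $K$ by
\[
\Gamma_2(z,z')=8\int\sin^2\tfrac{k\cdot(z-z')}4\,\sin^2\tfrac{k\cdot(z+z')}4\,\nu(k)dk\gtrsim(1\wedge|z-z'|)^2(1\wedge|z+z'|)^2.
\]
The lower bound holds because, in a fixed ball, the set of $k$ with $|\sin(k\cdot y)|\le\epsilon(1\wedge|y|)$ has measure $O(\epsilon)$, uniformly in $y\neq0$. In particular, $\Gamma_2^{-1/4}$ has uniformly bounded integrals over unit cubes.

We first replace $K_0$ by a Hilbert-Schmidt operator. In the Fourier variables, $K_0$ has a Gaussian kernel $g(\xi-\xi')$. For $\delta\in(0,1]$, let $K_1$ have the kernel
\[
\frac{g(\xi-\xi')}{1+i\delta(|\xi|^2-|\xi'|^2)}.
\]
Then $\|K_1\|\les1$ and $K_0-K_1=\delta(\cL+\mathcal D)K_1$. By \eqref{e.res}, $|\Xi(K_0-K_1)|\les\delta$. The absolute value of the kernel of $K_1$ is at most $g(\xi-\xi')\big(\delta|\xi|\,\big||\xi|-|\xi'|\big|\big)^{-1/2}$, whose integral in $\xi'$ is $O((\delta|\xi|)^{-1/2})$. Let $P$ be the projection on $|\xi|\le\Lambda:=\delta^{-2}$, and let $K_2=PK_1P$. Since $K_1$ is self-adjoint, Schur's test gives $\|K_1-K_2\|\les(\delta\Lambda)^{-1/4}=\delta^{1/4}$.

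We have $\|K_2\|_{\rm HS}^2\les\Lambda^d$. The kernel $K_2(z,z')$ is band limited, so the sum over unit cubes of $\sup|K_2|^2$ is $O(\Lambda^{3d})$. On Hilbert-Schmidt operators, $\cL$ is a skew-adjoint operator minus the multiplication by $\Gamma_2$. Hence $K_3=(\lambda-\cL)^{-1}K_2$ satisfies $\iint(\lambda+\Gamma_2)|K_3|^2\le\iint|K_2K_3|$. By \eqref{e.res} and the Cauchy-Schwarz inequality,
\[
|\Xi(K_2)|^2\le\lambda^2\|K_3\|_{\rm HS}^2\le\iint\frac{\lambda|K_2|^2}{\lambda+\Gamma_2}\le\iint\Big(\frac\lambda{\Gamma_2}\Big)^{1/4}|K_2|^2\les\lambda^{1/4}\delta^{-6d}.
\]
Altogether, $\Xi(K_0)\les\delta^{1/4}+\lambda^{1/8}\delta^{-3d}$. We take $\delta$ to be a small power of $\lambda$.
\end{proof}

\subsection{The weights}
Fix $c_1=\min(\frac{c_0}8,\frac1{16})$ and $\eta=c_1/6$. Let $\mu_\tau$ be the even probability measures defined by
\[
\partial_\tau\mu_\tau=\nu_\tau*\mu_\tau-R(0)\mu_\tau,\qquad\mu_0=\delta_0.
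\]
Their variance is $O(\tau^3)$. Put $\chi(y)=\la y\ra^{-d-\eta}$, $\chi_\tau=\chi*\mu_\tau$ and $\ell=\ell(\tau)=\la\tau\ra^{3/2}$.

\begin{lemma}\label{l.weight}
For $\tau\ge0$ and $j=0,1,2$,
\[
\chi_\tau(y)\gtrsim(\ell+|y|)^{-d-\eta},\qquad|\nabla^j\chi_\tau(y)|\les\ell^{\eta-j}(\ell+|y|)^{-d-\eta}.
\]
\end{lemma}

\begin{proof}
The lower bound follows from Chebyshev's inequality. For $\tau\le1$, the upper bound holds because each moment of $\mu_\tau$ is bounded. Let $\tau\ge1$. We have $\hat\mu_\tau(\zeta)=e^{-\tau\bar\Gamma(\tau\zeta)}$, where $\bar\Gamma(z)=\int_0^1\Gamma(sz)ds$. The function $\bar\Gamma$ is comparable to $1\wedge|z|^2$, has bounded derivatives, and satisfies $|\nabla\bar\Gamma|\les\bar\Gamma^{1/2}$. Therefore, for every $n$,
\[
|\nabla^n\hat\mu_\tau(\zeta)|\les\ell^n\exp\{-c\min(\tau,\ell^2|\zeta|^2)\}.
\]
Split $\mu_\tau=\mu'+\mu''$ by a smooth cutoff to $|\zeta|\le1/\tau$. Then $|\nabla^j\mu'(y)|\les\ell^{-d-j}\la y/\ell\ra^{-d-1}$, so $\chi*\nabla^j\mu'$ obeys the required bound. Moreover, $|(1-\Delta)^{-d}\mu''(y)|\les e^{-c\tau/2}\la y\ra^{-d-1}$. Convolving with $(1-\Delta)^d\nabla^j\chi$ gives $|\nabla^j\chi*\mu''|\les e^{-c\tau/2}\chi$, which suffices.
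\end{proof}

Set $\omega=\chi_\tau^{1/2}$, $\mathbf b=\tau\nabla\log\omega$ and $\theta=\theta(\tau)=\la\tau\ra^{-\frac12+\frac32\eta}$. We claim that
\begin{equation}\label{e.ratio}
|\mathbf b|\les\theta,\qquad\Big(\frac{\omega(y)}{\omega(y-\tau k)}\Big)^{\pm1}=1\pm k\cdot\mathbf b(y)+O\big(\theta^2\la k\ra^{d+4}\big).
\end{equation}
Indeed, Lemma \ref{l.weight} gives $\tau^j|\nabla^j\log\omega|\les\theta^j$ for $j=1,2$. For $\theta|k|\le1$, the claim is then Taylor's formula. For $\theta|k|>1$ we have $\ell^\eta\le|k|$, so the lemma bounds the ratio and its inverse by $C\la k\ra^{d+2}\le C\theta^2\la k\ra^{d+4}$.

\subsection{Moments of the local mass}

\begin{proposition}\label{p.mart}
Fix $t>0$ and $x\in\R^d$. Let $w_s=S(t-s)\psi(s)$ and $\cM_s=(\chi_{t-s}*|w_s|^2)(x)$. For every $n\ge1$ there is $C_n$, independent of $t,x,f$, such that
\[
\|\cM_s\|_{L^n_\omega}\le C_n\cM_0=C_n\big(\chi_t*|S(t)f|^2\big)(x),\qquad0\le s\le t.
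\]
\end{proposition}

\begin{proof}
We may take $x=0$ and $f\ne0$. Below, $\omega,\mathbf b,\theta$ are evaluated at $\tau=t-s$. Put
\[
\tilde w_s=\omega w_s,\qquad\tilde\psi_s=S(-\tau)\tilde w_s,\qquad\text{so that}\quad\cM_s=\|\tilde\psi_s\|_2^2>0.
\]

\emph{Step 1: the quadratic variation.} By \eqref{e.w} and \eqref{e.sq}, the drift of $|w_s|^2$ is $\nu_\tau*|w_s|^2-R(0)|w_s|^2$. So $\cM$ is a bounded martingale, and by \eqref{e.pars} and \eqref{e.gal},
\[
\frac{d\la\cM\ra_s}{ds}=\int\big|\big\la\tilde w_s,(\omega W_{k,\tau}\omega^{-1}-\omega^{-1}W_{k,\tau}\omega)\tilde w_s\big\ra\big|^2\nu(k)dk.
\]
By \eqref{e.ratio}, the inner product equals
\[
2k\cdot\big\la S(-\tau)(\mathbf b\tilde w_s),e^{ik\cdot}\tilde\psi_s\big\ra+O\big(\theta^2\la k\ra^{d+4}\cM_s\big).
\]
Let $A_s=\int_0^s\cM^{-2}d\la\cM\ra$ and $\sJ(u)=\sI(u)^{1/2}/\|u\|_2^2\le1$. From \eqref{e.bil} we obtain
\begin{equation}\label{e.dA}
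\frac{dA_s}{ds}\les\theta^2\big(\sJ(\tilde\psi_s)+\theta^2\big)\les1.
\end{equation}
The factor $\theta^2=\la\tau\ra^{-1+3\eta}$ just fails to be integrable. We gain a power of $\tau$ from $\sJ$.

\emph{Step 2: $\tilde\psi$ almost solves the linear equation.} The process $\tilde w$ satisfies \eqref{e.w}, with $G=0$, up to the additional terms $F_0\,ds+\sum_{j}F_j\,d\beta_j$, where
\[
F_0=(\partial_s\log\omega)\tilde w,\qquad F_j=-i(\omega E_j\omega^{-1}-E_j)\tilde w.
\]
The equation for $\mu_\tau$ and \eqref{e.ratio} give $|\partial_s\log\omega|\les\theta$. Using \eqref{e.pars} and \eqref{e.ratio} for the $F_j$, we get $\|F_0\|_2^2+\sum_j\|F_j\|_2^2\les\theta^2\cM_s$.

Fix $s_0$ with $\tau_0=t-s_0$ large, and let $L=\tau_0^{1/4}$. For $s\in[s_0,s_0+L]$, set $D_s=\tilde\psi_s-U(s,s_0)\tilde\psi_{s_0}$. The unperturbed equation conserves the mass, so the drift of $\|D_s\|_2^2$ is at most
\[
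C\theta\big(\|D_s\|_2\cM_s^{1/2}+\cM_s\big)\les\theta(\cM_s+\cM_{s_0}).
\]
Since $\cM$ is a martingale,
\[
\E[\|D_s\|_2^2\,|\,\cF_{s_0}]\les\theta(\tau_0)L\,\cM_{s_0}\les\tau_0^{-1/8}\cM_{s_0}.
\]
As $\sI^{1/4}$ is a norm dominated by $\|\cdot\|_2$, we have $|\sJ(u)-\sJ(v)|\les\|u-v\|_2/\|v\|_2$. Applying Lemma \ref{l.spread} to $U(s,s_0)\tilde\psi_{s_0}$, we conclude that
\begin{equation}\label{e.block}
\frac1L\int_{s_0}^{s_0+L}\E[\sJ(\tilde\psi_s)\,|\,\cF_{s_0}]\,ds\les L^{-c_0/2}+\tau_0^{-1/16}\les\tau_0^{-c_1}.
\end{equation}

\emph{Step 3: exponential moments.} Let $\tau_1$ be large and $s\le t-\tau_1$. Cover $[s,t-\tau_1]$ by consecutive intervals as in Step 2. By \eqref{e.dA} and \eqref{e.block},
\[
\E[A_{t-\tau_1}-A_s\,|\,\cF_s]\le C\int_{\tau_1/2}^\infty\tau^{-1+3\eta-c_1}d\tau=:\epsilon(\tau_1),
\]
and $\epsilon(\tau_1)\to0$ as $\tau_1\to\infty$. Iterating this bound, as in Khasminskii's lemma, gives $\E A_{t-\tau_1}^j\le j!\,\epsilon(\tau_1)^j$ for all $j$. By \eqref{e.dA}, the last $\tau_1$ units of time add at most $C\tau_1$ to $A$. Choosing $\tau_1$ according to $n$, we get $\E e^{2n^2A_t}\le C$. Finally, $\cM_s/\cM_0$ is the stochastic exponential of a martingale with quadratic variation $A$. By the Cauchy-Schwarz inequality, $\E(\cM_s/\cM_0)^n\le(\E e^{2n^2A_t})^{1/2}$.
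\end{proof}

\subsection{End of the proof}
For $t\le1$, \eqref{e.lin} follows from Lemma \ref{l.gron}. Let $t>1$. We apply the BDG inequality to $e^{R(0)s/2}w_s(x)$, for a.e.\ fixed $x$, and use \eqref{e.sq}:
\[
\|w_{t-1}(x)\|_{L^m_\omega}^2\les e^{-R(0)t}|S(t)f(x)|^2+\int_1^te^{-R(0)\tau}\big\|(\nu_\tau*|w_{t-\tau}|^2)(x)\big\|_{L^{m/2}_\omega}d\tau.
\]
Lemma \ref{l.weight} gives $\nu_\tau\les\tau^C\chi_\tau$ for $\tau\ge1$. By Proposition \ref{p.mart}, the integral is thus at most $C(\chi_t*|S(t)f|^2)(x)$. Now take the $L^{b/2}_x$ norm and use $\|\chi_t\|_{b/2}\les\ell(t)^{-d(1-2/b)}$. Since $m\ge b$, Minkowski's inequality shows that $\|w_{t-1}\|_{L^m_\omega L^b_x}$ is bounded by the right side of \eqref{e.lin}. Lemma \ref{l.gron} on $[t-1,t]$ completes the proof. \qed

\medskip
We also have $\sI(u)\les\|\chi*|u|^2\|_2^2$. Proposition \ref{p.mart} with $s=t$ therefore gives
\begin{equation}\label{e.I}
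\E\,\sI(\psi(t))\les\la t\ra^{-3d/2}\|f\|_2^4.
\end{equation}

\section{Proof of Theorem \ref{t.main}}\label{s.nl}

Fix $M=\|\phi_0\|_2$ and $\alpha\in(1,\alpha_*)$. Let $\bbP_f$ be the law of the solution with initial datum $f$, and let $\mathcal S$ be the event that the first bound in \eqref{e.rates} holds. This event is invariant under time shifts. Our goal is to prove that
\begin{equation}\label{e.goal}
\inf_{\|f\|_2\le M}\bbP_f[\mathcal S]>0.
\end{equation}

\subsection{Dispersed data}

\begin{proposition}\label{p.small}
There are $T_0,\delta_0>0$ such that $\bbP_f[\mathcal S]\ge\frac12$ whenever $\|f\|_2\le M$ and
\[
\sfs(f):=\|S(\cdot)f\|_{\cX([0,T_0])}\le\delta_0.
\]
\end{proposition}

\begin{proof}
Let $Y_n=L^p([n,n+1];L^{2p})$. The pair $(\frac{4p}{d(p-1)},2p)$ is admissible and its time exponent is at least $p$, so Strichartz norms control $Y_n$. Choose $\alpha'$ with $\alpha<\alpha'<\min(\alpha_*,\alpha p)$, and $m\ge2p$ with $m(\alpha'-\alpha)>p$. Theorem \ref{t.lin} gives
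\begin{equation}\label{e.Yn}
\|U(\cdot,0)f\|_{L^m_\omega Y_n}\les\la n\ra^{-\alpha_*/p}\|f\|_2.
\end{equation}
For $n+1\le T_0$, Lemma \ref{l.gron} also bounds the left side by $C_{T_0}\|S(\cdot)f\|_{Y_n}$. By interpolation between admissible pairs, this is at most $C_{T_0}\sfs(f)^cM^{1-c}$ with some $c>0$. Given $\epsilon>0$, we can thus choose $T_0$ and then $\delta_0$ so that
\[
\|U(\cdot,0)f\|_{L^m_\omega Y_n}\le\epsilon^p\la n\ra^{-\alpha'/p}\qquad\text{for all }n\ge0.
\]

Let $\sigma$ be the first time $t$ at which $\|\phi\1_{[0,t]}\|_{Y_n}=\epsilon\la n\ra^{-\alpha/p}$ for some $n$. Let $v_j$ solve \eqref{e.forced} with zero initial datum and forcing $G_j=N(\phi)\phi\,\1_{[j,j+1]\cap[0,\sigma]}$. We have $\|G_j\|_{L^1_tL^2_x}\le|\kappa|\epsilon^p\la j\ra^{-\alpha}$. Use \eqref{e.unit} on $[j,j+1]$, and afterwards \eqref{e.Yn} conditionally on $\cF_{j+1}$. This gives
\[
\|v_j\|_{L^m_\omega Y_n}\les\epsilon^p\la n-j\ra^{-\alpha_*/p}\la j\ra^{-\alpha},\qquad n\ge j.
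\]
Since $\alpha>1$, the process $\tilde\phi=U(\cdot,0)f+\sum_jv_j$ satisfies $\|\tilde\phi\|_{L^m_\omega Y_n}\les\epsilon^p\la n\ra^{-\alpha'/p}$. It coincides with $\phi$ up to time $\sigma$. By Chebyshev's inequality,
\[
\bbP[\sigma<\infty]\le\sum_n\bbP\big[\|\tilde\phi\|_{Y_n}\ge\epsilon\la n\ra^{-\alpha/p}\big]\les\epsilon^{(p-1)m}\sum_n\la n\ra^{-m(\alpha'-\alpha)/p}.
\]
For small $\epsilon$ this probability is at most $\frac12$, and $\mathcal S$ holds on $\{\sigma=\infty\}$.
\end{proof}

\subsection{Approximation of the nonlinear potential}
A bounded set of $L^2$ solutions has no uniform smoothness, because of Galilean boosts. Their moduli do, in subcritical norms.

\begin{lemma}\label{l.equi}
Let $I$ be a bounded interval and $1<a<q$. Then
\[
\lim_{y\to0}\ \sup_{\|f\|_2\le1}\big\|\,|S(t)f(x+y)|-|S(t)f(x)|\,\big\|_{L^a_t(I;L^r_x)}=0.
\]
\end{lemma}

\begin{proof}
The $L^a_tL^r_x$ norm of $S(t)f$ on $I$ remains bounded under small changes of both exponents. By interpolation, it suffices to prove the claim in $L^\rho(I\times\R^d)$ for one $\rho\in(2,2+\frac4d)$.

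Let $\|f_n\|_2\le1$ and $y_n\to0$. We use the linear profile decomposition \cite{MV,CK,BV}. Along a subsequence, for every $J$ we have $S(t)f_n=\sum_{j\le J}u^j_n(t)+S(t)g^J_n$, where
\[
|u_n^j(t,x)|=(\lambda_n^j)^{-d/2}\Big|S\Big(\frac{t-t_n^j}{(\lambda_n^j)^2}\Big)f^j\Big|\Big(\frac{x-x_n^j-t\xi_n^j}{\lambda_n^j}\Big),\qquad f^j\in L^2.
\]
Here $\|u_n^ju_n^k\|_{L^{1+2/d}_{t,x}}\to0$ for $j\ne k$, while $\limsup_n\|g_n^J\|_2\le1$ and $\limsup_n\|S(t)g_n^J\|_{L^{2+4/d}_{t,x}}\to0$ as $J\to\infty$. Interpolating with the $L^2$ bounds, we see that $|S(t)f_n|-(\sum_{j\le J}|u_n^j|^2)^{1/2}$ tends to zero in $L^\rho(I\times\R^d)$, as $n\to\infty$ and then $J\to\infty$.

It remains to treat each $|u_n^j|$ separately. If $\lambda_n^j$ is bounded below, Strichartz estimates bound its increment by $C\|f^j(\cdot+y_n/\lambda_n^j)-f^j\|_2$, which tends to zero. If $\lambda_n^j\to0$, then $u_n^j$ itself tends to zero in $L^\rho(I\times\R^d)$. To see this, we may assume by density that $f^j$ is a Schwartz function. Then
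\[
\|u_n^j(t)\|_\rho^\rho\les\min\big(1/\lambda_n^j,\ \lambda_n^j/|t-t_n^j|\big)^{d(\rho-2)/2},
\]
and the integral over $I$ tends to zero because $d(\rho-2)/2<2$.
\end{proof}

Let $\varrho$ be a Schwartz probability density with compactly supported Fourier transform, and let $\varrho_\Lambda=\Lambda^d\varrho(\Lambda\,\cdot)$. For $\psi=U(\cdot,0)f$, define the adapted real potential
\begin{equation}\label{e.h}
h_\Lambda=\varrho_\Lambda*\big(N(\psi)\1_{\{\Lambda^{-1}\le|\psi|\le\Lambda\}}\big).
\end{equation}

\begin{lemma}\label{l.approx}
Let $I=[0,T]$, $a\ge1$ and $a(p-1)<q$. As $\Lambda\to\infty$, $h_\Lambda-N(\psi)\to0$ in $L^a(I;L^{r/(p-1)})$ in probability, uniformly in $\|f\|_2\le M$.
\end{lemma}

\begin{proof}
Choose $a_1$ with $\max(1,a(p-1))<a_1<q$, and let $Z=L^{a_1}(I;L^r)$. We have
\[
\|\psi\1_{\{|\psi|<1/\Lambda\}}\|_r^r\le\Lambda^{2-r}M^2,\qquad|\psi|\1_{\{|\psi|>\Lambda\}}\le\Lambda^{-c}|\psi|^{1+c}.
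\]
For small $c>0$, the $Z$ norm of $|\psi|^{1+c}$ has bounded moments by \eqref{e.unit}. So the truncation in \eqref{e.h} is negligible.

For the mollification, we use $|u^{p-1}-v^{p-1}|\les|u-v|^{c'}(u+v)^{p-1-c'}$, valid for $u,v\ge0$ and $c'=\min(1,p-1)$. It thus suffices to show that $\sup_{|y|\le\delta}\||\psi(\cdot,\cdot+y)|-|\psi|\|_Z\to0$ in probability as $\delta\to0$, uniformly in $f$. Cut $I$ into $n$ equal intervals $[t_j,t_{j+1})$, and put $\psi_n(t)=S(t-t_j)\psi(t_j)$ on each of them. By \eqref{e.ss}, $\E\|\psi-\psi_n\|_{\cX(I)}^q\les n^{1-q/2}$, which tends to zero. For fixed $n$, Lemma \ref{l.equi} applies to each piece of $\psi_n$.
\end{proof}

\subsection{A change of measure}\label{s.girs}
Using the noise as a control is a classical way to prove irreducibility, and it was used in \cite{dBD2} to produce blow-up. Here we need the cost of the control to be uniform over a ball of $L^2$.

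\begin{proposition}\label{p.girs}
There is $c_2>0$ with the following property. For every $f$ with $\|f\|_2\le M$, there is a deterministic time $t$ such that $\bbP_f[\sfs(\phi(t))\le\delta_0]\ge c_2$.
\end{proposition}

\begin{proof}
All bounds and limits below are uniform in $f$. Let $\psi=U(\cdot,0)f$. We have
\[
S(u)\psi(t)=e^{R(0)u/2}\,\E[\psi(t+u)\,|\,\cF_t].
\]
By Jensen's inequality, Theorem \ref{t.lin} and the Strichartz estimate, $\E\,\sfs(\psi(t))^q\to0$ as $t\to\infty$. Fix $T$ such that
\begin{equation}\label{e.psismall}
\bbP[\sfs(\psi(t))>\delta_0/2]\le\tfrac18\qquad\text{for all }t\ge T.
\end{equation}
From now on, time norms are taken over $I=[0,T+1]$, and constants may depend on $T$ and $T_0$.

\emph{Step 1: the shifted noise.} Let $h=h_\Lambda$. Its Fourier transform has compact support, and $\|h(t)\|_2\le C_\Lambda M$. Since $\hat R>0$, we can write $h=\sum_jh_je_j$ with
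\[
\sum_jh_j(t)^2=(2\pi)^{-d}\int\frac{|\hat h(t,k)|^2}{\hat R(k)}dk\le C'_\Lambda.
\]
By Girsanov's theorem, $B'=B-\int_0^\cdot h\,ds$ has the law of the original noise on $I$ under a measure $\bbQ$ equivalent to $\bbP$. By the Cauchy-Schwarz inequality, every event $\mathcal A$ satisfies
\begin{equation}\label{e.cost}
\bbQ[\mathcal A]\ge e^{-C'_\Lambda(T+1)}\,\bbP[\mathcal A]^2.
\end{equation}
Let $\phi$ be the solution of \eqref{e.main} driven by $B'$, with $\phi(0)=f$. Under $\bbQ$ its law is $\bbP_f$. Under $\bbP$ it solves the equation with noise $B$ and potential $N(\phi)-h$. By \eqref{e.cost}, it suffices to find $\Lambda$, independent of $f$, such that $\bbP[\sfs(\phi(t))\le\delta_0]\ge\frac12$ for some $t\in I$. We work under $\bbP$.

By \eqref{e.hold}, $\|h\|_\cW\les\|\psi\|_\cX^{p-1}$ uniformly in $\Lambda$. By \eqref{e.unit} and Lemma \ref{l.apriori}, the random variables $\|\psi\|_\cX$, $\|h\|_\cW$ and $\|\phi\|_\cX$ are therefore tight, uniformly in $\Lambda$. The difference $v=\phi-\psi$ solves \eqref{e.forced} with $v(0)=0$ and $G=(N(\phi)-h)\phi$. We have
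\begin{equation}\label{e.G}
|G|\les H|v|+|N(\psi)-h|\,|\psi|,\qquad H:=|\phi|^{p-1}+|\psi|^{p-1}+|h|.
\end{equation}
In particular, $\|G\|_{L^{q'}L^{r'}}$ is tight.

\emph{Step 2: $G$ is small in a subcritical norm.} We use non-admissible exponents, as in \cite{CW}. Fix $q_1$ with $\max(2,q/2)<q_1<q$, and define $q_2,q_3\in(1,\infty)$ by
\[
\frac1{q_2}=\frac1{q_1}+1-\gamma=\frac1{q_3}+\frac1q.
\]
Apply Lemma \ref{l.gron} with $s=t$ and $m=q_1$, together with the dispersive bound $\|S(u)\|_{L^{r'}\to L^r}\les u^{-\gamma}$. Integrating in $t$ and using the Hardy-Littlewood-Sobolev inequality pathwise, we get
\begin{equation}\label{e.exotic}
\E\|v\|_{L^{q_1}L^r}^{q_1}\les\E\|G\|_{L^{q_2}L^{r'}}^{q_1}.
\end{equation}
This holds for any adapted forcing, hence also on $[0,\sigma]$ for a stopping time $\sigma$. Since $1/q_3>1-\gamma\ge(p-1)/q$, Lemma \ref{l.approx} applies with $a=q_3$. As $\|\psi\|_\cX$ has bounded moments of all orders, it follows that
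\[
o_\Lambda:=\|(N(\psi)-h)\psi\|_{L^{q_1}_\omega L^{q_2}L^{r'}}\to0\qquad\text{as }\Lambda\to\infty.
\]

Partition $I$ by stopping times $\sigma_j$, ending an interval when $\|H\|_\cW+\|v\|_\cX$ on it reaches a small constant $\epsilon$. The number of intervals is tight. Let $y_j$ be the norm of $v\1_{[0,\sigma_j]}$ in $L^{q_1}_\omega L^{q_1}L^r$, which is finite. By \eqref{e.G}, \eqref{e.exotic} and H\"older's inequality,
\[
y_{j+1}\le C(\epsilon y_{j+1}+j\epsilon y_j+o_\Lambda),\qquad y_0=0.
\]
Taking $C\epsilon\le\frac12$, we find that $y_j\to0$ for each $j$. So $\|v\|_{L^{q_1}L^r}\to0$ in probability. By \eqref{e.G} again,
\begin{equation}\label{e.Gsmall}
\|G\|_{L^1L^{r'}}\to0\quad\text{in probability, as }\Lambda\to\infty.
\end{equation}

\emph{Step 3: the choice of $t$.} Choose $K$, independent of $\Lambda$, such that $\bbP[\|G\|_{L^{q'}L^{r'}}\ge K]\le\frac18$. Let $\tilde G$ be $G$ switched off as soon as its $L^{q'}L^{r'}$ norm reaches $K$ or its $L^1L^{r'}$ norm reaches $\delta$. Let $\tilde v$ be the corresponding solution of \eqref{e.forced}. By Lemma \ref{l.gron} with $m=q$,
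\begin{align*}
\int_T^{T+1}\E\,\sfs(\tilde v(t))^qdt&\les\E\int_0^{T_0}\!\!\int_I\Big(\int_0^t(u+t-s)^{-\gamma}\|\tilde G(s)\|_{r'}ds\Big)^qdt\,du\\
&\les\int_0^{T_0}\min(K,u^{-\gamma}\delta)^q\,du.
\end{align*}
The bound by $K$ is again the Hardy-Littlewood-Sobolev inequality. The last integral tends to zero with $\delta$. We fix $\delta$ so small that $\bbP[\sfs(\tilde v(t))>\delta_0/2]\le\frac18$ for some $t\in[T,T+1]$. By \eqref{e.Gsmall}, we can then fix $\Lambda$ such that $\tilde v=v$ on $I$ with probability at least $\frac34$. Together with \eqref{e.psismall}, this gives $\bbP[\sfs(\phi(t))\le\delta_0]\ge\frac12$.
\end{proof}

\subsection{End of the proof}\label{s.end}
Propositions \ref{p.small} and \ref{p.girs}, the conservation of mass and the Markov property give \eqref{e.goal}, with the lower bound $c_2/2$. Hence
\[
\bbP[\mathcal S\,|\,\cF_n]=\bbP_{\phi(n)}[\mathcal S]\ge c_2/2\qquad\text{for all }n.
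\]
By L\'evy's zero-one law, the left side converges to $\1_{\mathcal S}$. So $\mathcal S$ holds almost surely.

On $\mathcal S$, the mass identity for \eqref{e.forced} yields
\begin{equation}\label{e.tail}
\sup_{t\ge n}\|\phi(t)-U(t,n)\phi(n)\|_2\le|\kappa|\int_n^\infty\|\phi(s)\|_{2p}^p\,ds=O(n^{1-\alpha}).
\end{equation}
Since $U(t,0)=U(t,n)U(n,0)$ and $U(n,0)$ is unitary, $U(n,0)^*\phi(n)$ is a Cauchy sequence in $L^2$. Its limit $\phi_+$ satisfies the second bound in \eqref{e.rates}. \qed

\section{Proof of Theorem \ref{t.gauss}}\label{s.gauss}

The map $\phi(\eps^{-2}+s)\mapsto X^\eps_\cdot(s)$ is a fixed multiple of an isometry of $L^2$. By \eqref{e.tail}, we may therefore replace $\phi(t)$ by $U(t,j)\phi(j)$ with $j$ large. After conditioning on $\cF_j$, we are left with $\psi(t)=U(t,0)f$, where $f$ is deterministic and $\|f\|_2=\|\phi_0\|_2$. We follow the martingale approach of \cite{GK}, with \eqref{e.I} in place of the diagram expansion used there.

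For a.e.\ $\xi$, we have $dX^\eps_\xi=-\frac12R(0)X_\xi^\eps\,ds+d\cM^\eps_\xi$, where the martingale $\cM^\eps_\xi$ satisfies
\[
d\la\cM^\eps_\xi,\overline{\cM^\eps_\xi}\ra=\eps^{-d}\mathcal Q_t(\xi/\eps)ds,\qquad|d\la\cM^\eps_\xi,\cM^\eps_\xi\ra|=\eps^{-d}|\tilde{\mathcal Q}_t(\xi/\eps)|ds.
\]
Here $t=\eps^{-2}+s$ and, with $C_t(z)=\int\psi(t,y+z)\overline{\psi(t,y)}dy$,
\begin{align*}
\mathcal Q_t(\xi)&=\int R(z)C_t(z)e^{-i\xi\cdot z}dz,\\
\tilde{\mathcal Q}_t(\xi)&=\iint R(z)\psi(t,y+\tfrac z2)\psi(t,y-\tfrac z2)e^{-2i\xi\cdot y}dz\,dy.
\end{align*}
By Plancherel's theorem and \eqref{e.I},
\begin{equation}\label{e.Q1}
\E\|\tilde{\mathcal Q}_t\|_2^2\les\E\big\||R|*|\psi(t)|^2\big\|_2^2\les\la t\ra^{-3d/2}.
\end{equation}

By It\^o's formula, $C_t(z)+\Gamma(z)\int_0^tC_u(z)du$ is a martingale. By \eqref{e.bil}, its quadratic variation grows at the rate
\[
\int|e^{ik\cdot z}-1|^2\Big|\int\psi(t,y+z)\overline{\psi(t,y)}e^{ik\cdot y}dy\Big|^2\nu(k)dk\les\Gamma(z)\,\sI(\psi(t)).
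\]
Since $\int R^2\Gamma e^{-2u\Gamma}dz\les\la u\ra^{-1-d/2}$, we obtain
\begin{equation}\label{e.Q2}
\E\|\mathcal Q_t-\E\mathcal Q_t\|_2^2\les\int_0^t\la t-u\ra^{-1-d/2}\la u\ra^{-3d/2}du\les\la t\ra^{-1-d/2}.
\end{equation}
Moreover, $\E C_t(z)=e^{-t\Gamma(z)}C_0(z)$. By dominated convergence, uniformly in $\xi$ and for bounded $s$,
\[
\eps^{-d}\E\mathcal Q_t(\xi/\eps)=\int R(\eps z)e^{-t\Gamma(\eps z)}C_0(\eps z)e^{-i\xi\cdot z}dz\to R(0)\|\hat f\|_2^2\,\mathsf g(\xi).
\]

The rescaling multiplies the squared norms in \eqref{e.Q1} and \eqref{e.Q2} by $\eps^{-d}$, and the results are $O(\eps^2)$. Hence any sequence $\eps\to0$ has a subsequence along which, for a.e.\ $\xi$, the two brackets converge in probability on bounded time intervals. Their limiting rates are $R(0)\|\hat f\|_2^2\mathsf g(\xi)$ and $0$. By the martingale central limit theorem, $\cM^\eps_\xi-\cM^\eps_\xi(-L)$ converges to a circular complex Brownian motion with this variance rate, for every $L$. Finally,
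\[
X^\eps_\xi(s)=e^{-\frac12R(0)(s+L)}X^\eps_\xi(-L)+\int_{-L}^se^{-\frac12R(0)(s-s')}d\cM_\xi^\eps(s').
\]
The first term has $L^2(d\xi)$ norm $e^{-\frac12R(0)(s+L)}\|\hat f\|_2$. Letting $\eps\to0$ and then $L\to\infty$ proves the theorem. \qed

\section{Proofs of the results from Section \ref{s.disc}}\label{s.comp}

\subsection{Proof of Proposition \ref{p.sharp}}
We adapt Glassey's pairing argument \cite{Glassey}. Let $M=\|\phi_0\|_2$. For a datum $f$ with $\|f\|_2=M$, put $\psi=U(\cdot,0)f$, $v=\phi-\psi$ and $\mathcal A=\{\sup_t\|v(t)\|_2\le\epsilon\}$. We claim that $\bbP[\mathcal A]\le\frac12$ for some $\epsilon>0$ independent of $f$.

The claim implies the proposition. Indeed, let $\mathcal A_j$ be the event that the left side of \eqref{e.tail} is at most $\epsilon$ for all $n\ge j$. The claim gives $\bbP[\mathcal A_j|\cF_n]\le\frac12$ for $n\ge j$, so $\bbP[\mathcal A_j]=0$ by L\'evy's law. But \eqref{e.scat} implies $\mathcal A_j$ for some $j$.

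Suppose that $\bbP[\mathcal A]>\frac12$. We have $\frac d{dt}\la\psi,\phi\ra=-i\kappa\la\psi,|\phi|^{p-1}\phi\ra$. Distinguishing the cases $|v|\le|\psi|/2$ and $|v|>|\psi|/2$, we see that
\[
{\rm Re}\,(\bar\psi|\phi|^{p-1}\phi)\ge2^{-p}|\psi|^{p+1}-C|\psi||v|^p.
\]
With $b=2/(2-p)$, H\"older's inequality gives
\begin{equation}\label{e.glassey}
\E\Big[\1_{\mathcal A}\int_0^t\|\psi(s)\|_{p+1}^{p+1}ds\Big]\les1+\epsilon^p\int_0^t\E\|\psi(s)\|_b\,ds\les1+\epsilon^p\int_0^t\la s\ra^{-\alpha_*}ds.
\end{equation}
The last step uses Theorem \ref{t.lin} and the fact that $b$ belongs to an admissible pair.

On the other hand, $\E|\psi(s)|^2=\mu_s*|S(s)f|^2$, and the measures $|S(s)f|^2dx$ are tight on the scale $s$. So, with $C$ independent of $f$ and for $s\ge s_0(f)$, the expected mass outside $\{|x|\le Cs^{3/2}\}$ is at most $M^2/8$. With probability at least $\frac34$, this ball then carries half of the mass, and H\"older's inequality gives $\|\psi(s)\|_{p+1}^{p+1}\gtrsim s^{-\alpha_*}$. The left side of \eqref{e.glassey} is thus at least $c\int_{s_0}^ts^{-\alpha_*}ds$, with $c>0$ independent of $f$. Since $\alpha_*\le1$, this contradicts \eqref{e.glassey} for small $\epsilon$ and large $t$. \qed

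\subsection{Proof of Proposition \ref{p.large}}
Proposition \ref{p.small} holds for any $M$. Indeed, up to the stopping time in its proof the forcing is bounded in $L^1_tL^2_x$, so the solution cannot blow up. In Proposition \ref{p.girs}, the mass condition was used only to ensure that $\|\phi\|_{\cX(I)}$ is finite and tight. For the fixed datum $f=\phi_0$, we obtain this directly as $\Lambda\to\infty$.

By dominated convergence, $h_\Lambda\to N(\psi)$ in $\cW$ almost surely. Let $\sigma$ be the first time at which $\|v\|_{\cX([0,t])}=1$, capped at $T+1$. Up to time $\sigma$ the solution exists and $\|\phi\|_\cX\le\|\psi\|_\cX+1$. Step 2 of the proof of Proposition \ref{p.girs} now works on $[0,\sigma]$ with $q_1=q$, and it gives $\|v\|_{\cX([0,\sigma])}\to0$ in probability. Hence $\bbP[\sigma=T+1]\to1$. The rest of that proof is unchanged, so $\bbP_{\phi_0}[\mathcal S]>0$. On $\mathcal S$, we construct $\phi_+$ as in Section \ref{s.end}. \qed

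\end{document}
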